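\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\arabic*), ref=(\arabic*), itemsep=0em}
\usepackage[colorlinks, citecolor=blue]{hyperref}

\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\HGor}{\Hilb^{\mathrm{Gor}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Gor}{\cG^{\mathrm{or}}}
\newcommand{\Giso}{\cG^{\mathrm{iso}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ko}{\mathrm{ko}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\gp}{\mathrm{gp}}
\DeclareMathOperator{\Spec}{Spec}
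\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\title{The topology of the Gorenstein locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Gorenstein locus of the Hilbert scheme of $d$ points on a smooth complex variety of large dimension. We prove that its integral homology stabilizes as $d$ grows, and we identify the limit. For affine space it is $BU\times BSU\times BU\langle 8\rangle\times BU\langle 12\rangle\times\cdots$. For every $d$ we also show that the Gorenstein locus of $\Aff^\infty$ has cohomology of Hodge--Tate type, and we compute its weight series.
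\end{abstract}

\maketitle

\section{Introduction}

A finite scheme $Z=\Spec A$ over $\CC$ is Gorenstein if the $A$-module $\omega=\Hom_\CC(A,\CC)$ is free of rank one. The Gorenstein subschemes of degree $d$ of a variety $X$ form an open subset $\HGor_d(X)$ of the Hilbert scheme. There are two reasons to ask for its topology. It is the part of the Hilbert scheme that governs secant and cactus varieties~\cite{BB}. Moreover, the cohomology of $\HGor_d(\Aff^\infty)=\bigcup_n\HGor_d(\Aff^n)$ is the ring of characteristic classes of Gorenstein covers of degree $d$, and these include all finite surjective maps of degree $d$ between smooth varieties.

The Gorenstein locus lies between two spaces for which much is known. The whole Hilbert scheme $\Hilb_d(\Aff^\infty)$ has the homotopy type of $BU(d-1)$, by~\cite{HJNTY}. The locus of local complete intersections gives, for $d\to\infty$, the infinite loop space of algebraic cobordism~\cite{BEHKSY}. Gorenstein schemes \emph{together with a trivialization of $\omega$} give hermitian $K$-theory~\cite{HJNY}. These results leave open the case of the Gorenstein locus itself, which is the subject of this article.

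The answer differs from those for the Hilbert scheme and for hermitian $K$-theory. Let $\pi$ be the universal family and put $\cE_j=\pi_*(\omega^{\otimes j})$, a vector bundle of rank $d$.

\begin{example}\label{ex:degreeFour}
Let $d=4$ and consider the rational cohomology class
\[
\kappa=\ch_2(\cE_2)-\ch_2(\cE_0)-c_1(\cE_0)^2 .
\]
We evaluate it on algebras with a torus action, giving the variables $x,y$ the weights $u,v$. For $\CC[x,y]/(x^2,y^2)$ the Chern roots of $\cE_0$ are $0,u,v,u+v$, and those of $\cE_2$ are obtained by subtracting $2(u+v)$. Here $\kappa=0$, while $c_1(\cE_0)^2$ and $c_2(\cE_0)$ are linearly independent. For $\CC[x]/(x^2)\times\CC\times\CC$ we get $\kappa=u^2$. So $\kappa$ is not a polynomial in the Chern classes of $\cE_0$, and by~\cite{HJNTY} it does not extend to $\Hilb_4(\Aff^\infty)$. It also vanishes on every family with trivial $\omega$, because there $\cE_2\simeq\cE_0\simeq\cE_0^\vee$.
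\end{example}

Let $\ku$ be the connective complex $K$-theory spectrum. Our main result is the following.

\begin{theorem}[{\S\ref{sec:proofMain}}]\label{thm:main}
Let $X$ be a smooth connected quasi-projective variety of dimension $n\geq d\geq1$, and let $m=\min(d,\,2n-2d+3)$. There is a map
\[
\HGor_d(X)\to \Omega^\infty_0\Big(\bigoplus_{j\geq 0}\Sigma^{4j}\ku\wedge X_+\Big)
\]
which is bijective on $H_i(-;\ZZ)$ for $i<m$ and surjective for $i=m$. If $X$ is simply connected, the same holds for homotopy groups.
\end{theorem}

For $X=\Aff^n$ the target is $BU\times BSU\times BU\langle 8\rangle\times BU\langle 12\rangle\times\cdots$, where $BU\langle k\rangle$ is the $(k-1)$-connected cover of $BU$. In concrete terms we obtain the following.

\begin{corollary}[{\S\ref{sec:classes}}]\label{cor:affine}
Let $n\geq d$ and $m=\min(d,\,2n-2d+3)$.
\begin{enumerate}
\item\label{it:homotopy} For $0<i<m$ the group $\pi_i\HGor_d(\Aff^n)$ is zero if $i$ is odd, and is free abelian of rank $\lfloor i/4\rfloor+1$ if $i$ is even.
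\item\label{it:ring} In degrees less than $m$, the ring $H^*(\HGor_d(\Aff^n);\QQ)$ agrees with the polynomial ring on the classes $\ch_k(\cE_j)$, where $k\geq1$ and $1\leq j\leq\lfloor k/2\rfloor+1$.
\item\label{it:torsion} For every prime $p$, the integral homology of $\HGor_d(\Aff^n)$ has $p$-torsion once $m$ is large enough.
\end{enumerate}
\end{corollary}

Thus the stable Betti numbers $b_0,b_2,b_4,\ldots$ are $1,1,3,5,11,18,\ldots$.

We also have a result outside the stable range. This is less expected, since in high dimension the Gorenstein locus is reducible for $d\geq14$, see~\cite{CJN}, and can be nonreduced~\cite{Oszer}. Write
\[
\Exp\Big(\sum_{k\geq0,\,d\geq1} a_{k,d}\,q^kz^d\Big)=\prod_{k,d}(1-q^kz^d)^{-a_{k,d}},
\]
and let $\Log$ be the inverse operation.

\begin{theorem}[{Section~\ref{sec:weights}}]\label{thm:weights}
For all $d$ and $i$ the mixed Hodge structure $H^i_d=H^i(\HGor_d(\Aff^\infty);\QQ)$ has only types $(k,k)$. The series
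\[
P_d(q)=\sum_{i,k}(-1)^i\dim\big(\gr^W_{2k}H^i_d\big)\,q^k
\]
is well defined, and $\sum_{d\geq0}P_d(q)z^d=\Exp\big(\Log(F)/(1-q)\big)$, where
\[
F=1+(1-q)z+\sum_{d\geq2}z^d\prod_{i=1}^{\lfloor d/2\rfloor-1}\frac1{1-q^{2i}} .
\]
\end{theorem}

\subsection{Connections to quadratic forms}
An \emph{orientation} of $A$ is a generator of $\omega$, that is, a functional $\varphi\colon A\to\CC$ for which the form $(a,b)\mapsto\varphi(ab)$ is nondegenerate. Let $\cG_d$ and $\Gor_d$ be the stacks of Gorenstein algebras and of oriented Gorenstein algebras of degree $d$. The map $\Gor_d\to\cG_d$ is smooth, but it is not a fibration: over a scheme with $r$ points its fiber is homotopy equivalent to $(\CC^*)^r$. So we have to divide by one circle for each point of the support, while the number of points varies. This is achieved by taking the quotient by a single circle in the category of commutative monoids.

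\begin{theorem}[{Theorem~\ref{thm:colimit}}]\label{thm:introColimit}
Regard $\coprod_d\Gor_d$ as an $E_\infty$-space under disjoint union, and let $\CC^*$ act by rescaling orientations. The natural map from the homotopy quotient of this action, formed in $E_\infty$-spaces, to $\coprod_d\cG_d$ is an isomorphism on integral homology.
\end{theorem}

After group completion, oriented algebras give real $K$-theory $\ko$. The summands $\Sigma^{4j}\ku$ in Theorem~\ref{thm:main} come from the resulting circle action on $\ko$.

\subsection{Earlier work}
For $d\leq5$ Gorenstein covers have structure theorems~\cite{CE, Casnati}. For general $d$ we are not aware of earlier results on the homotopy type of $\HGor_d(\Aff^\infty)$ beyond connectedness.

The closest work is that of Hoyois, Jelisiejew, Nardin and Yakerson~\cite{HJNY}. They show that oriented algebras and quadratic forms have motivically equivalent group completions, and that the oriented algebras with $\varphi(1)=0$ contract onto $BO_{d-2}$. We use their contraction and recall it in Lemma~\ref{lem:cone}; a version for schemes apolar to a quadric appears in~\cite{RS}. Proposition~\ref{prop:oriented} gives the topological form of their first theorem with an explicit range in each degree $d$.

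Several of our tools are adapted from topology. Configurations with labels as models for $K$-homology go back to Segal~\cite{Segal}. The use of derived indecomposables for homological stability follows~\cite{GKRW}. The plethystic formula in Section~\ref{sec:weights} is an analogue, for cohomology with supports, of the formula for Hilbert schemes in~\cite{GLM}.

Our results concern complex points and ambient dimension $n\geq d$. We do not prove a motivic refinement. Outside the stable range we determine the series $P_d$, but not the individual Betti numbers.

\subsection{Legend}
Section~\ref{sec:oriented} gives a criterion for comparing smooth families fiber by fiber, and applies it to oriented algebras. Section~\ref{sec:forgetting} removes the orientation. Section~\ref{sec:stable} contains the stability theorem and the computation of the limit. Section~\ref{sec:weights} treats Hodge structures and does not depend on Section~\ref{sec:stable}.

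\subsection{Notation}
All our stacks are disjoint unions of quotients of separated $\CC$-schemes of finite type by linear algebraic groups. A stack $\cS$ has a homotopy type $|\cS|$, which for $[S/G]$ is the Borel construction of $G(\CC)$ acting on $S(\CC)$. The functor $|-|$ preserves finite products and can be computed from the \v{C}ech nerve of a smooth atlas~\cite[\S3]{Blanc}. The homology of $\cS$ means that of $|\cS|$, and the homology of a pair means that of the mapping cone. We put $T=|\Gm|$, so that $BT=\CC\PP^\infty$.

Colimits and tensor products are always derived. A map is \emph{$m$-connected} if it is bijective on $\pi_i$ for $i<m$ and surjective for $i=m$. It is \emph{homologically $m$-connected} if the same holds for integral homology.

The letter $X$ denotes a smooth connected quasi-projective variety. We let $\cG_d(X)$ be the stack of Gorenstein schemes $Z$ of degree $d$ with an arbitrary morphism $Z\to X$. For $d\geq2$ we let $\Giso_d\subset\Gor_d$ be given by $\varphi(1)=0$. Omitting the index $d$ means taking the disjoint union over all $d\geq0$.

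\section{Oriented algebras}\label{sec:oriented}

We cannot control the singularities of $\cG_d$. We therefore only compare stacks that are smooth over a common base, and for these it suffices to look at fibers.

\subsection{Comparing fibers}
By a \emph{smooth $\cS$-scheme} we mean a morphism $\cY\to\cS$ that is schematic, separated, smooth and of finite type. No properness is required.

\begin{lemma}[fiber criterion]\label{lem:fiber}
Let $(\cY_\alpha)$ be a diagram of smooth $\cS$-schemes with compatible maps to a smooth $\cS$-scheme $\cY$. If $\colim_\alpha|\cY_{\alpha,s}|\to|\cY_s|$ is $m$-connected for every $s\in\cS(\CC)$, then $\colim_\alpha|\cY_\alpha|\to|\cY|$ is $m$-connected.
\end{lemma}

\begin{proof}
Colimits of $m$-connected maps are $m$-connected. Passing to the \v{C}ech nerve of an atlas, we may thus assume that $\cS=S$ is a scheme. We use sheaves of spaces on $S(\CC)$.

If $f\colon Y\to S$ is smooth, then $Y(\CC)\to S(\CC)$ is, locally on the source, a projection $U\times\CC^k\to U$ with $U\subset S(\CC)$ open. For such maps $f^*$ has a left adjoint $f_\sharp$ that commutes with base change~\cite[\S3]{Volpe}. Put $h(Y)=f_\sharp(*)$. This sheaf is functorial in $Y$, and its stalk at $s$ is $|Y_s|$. Connectivity of a map of sheaves is detected on stalks, so $\colim h(Y_\alpha)\to h(Y)$ is $m$-connected.

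Let $p$ be the map from $S(\CC)$ to a point. Complex varieties are triangulable, so $p^*$ has a left adjoint $p_\sharp$, and $p_\sharp h(Y)=(pf)_\sharp(*)=|Y|$, see~\cite[\S A.1, \S A.4]{HA}. The functor $p_\sharp$ preserves colimits. It also preserves $m$-connected maps, because its right adjoint preserves truncated maps. The claim follows.
\end{proof}

\begin{corollary}\label{cor:excision}
Let $\cU\subset\cS$ be open. Let $\cY'\to\cY$ be a map of smooth $\cS$-schemes which is a homotopy equivalence on the fibers over all points outside $\cU$. Then $|\cY|$ is the homotopy pushout of $|\cY'|\leftarrow|\cY'_\cU|\to|\cY_\cU|$.
\end{corollary}

\begin{proof}
The statement holds on each fiber, so Lemma~\ref{lem:fiber} applies for every $m$.
\end{proof}

The stacks $\Gor_d$ and $\Giso_d$ are smooth $\cG_d$-schemes, being open in the vector bundles $\cE_0^\vee$ and $(\cE_0/\mathcal{O})^\vee$. So is $\cG_d(X)$, which is a Weil restriction of $X$. If $Z$ has $r$ points, then the fiber $\Hom(Z,X)$ is an iterated bundle of affine spaces over $X^r$.

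\begin{lemma}\label{lem:hilb}
If $n=\dim X\geq d$, then the open immersion $\HGor_d(X)\to\cG_d(X)$ is $(2n-2d+3)$-connected. In particular, $\HGor_d(\Aff^\infty)$ has the homotopy type of $\cG_d$.
\end{lemma}

\begin{proof}
For $d=1$ the map is an isomorphism, so let $d\geq2$. A morphism $Z\to X$ fails to be an embedding if it identifies two points, or if it is not injective on some tangent space of $Z$. In the manifold $\Hom(Z,X)$ the first condition has codimension $n$. For a tangent space of dimension $e\leq d-1$, the second has codimension $n-e+1$. Both numbers are at least $c=n-d+2$. The inclusion of the complement of a closed subvariety of codimension at least $c$ in a manifold is $(2c-1)$-connected, and we apply Lemma~\ref{lem:fiber}. Finally, $\cG_d(\Aff^n)$ is a vector bundle over $\cG_d$.
\end{proof}

\subsection{The underlying quadratic form}
Forgetting the multiplication gives a map $\Gor_d\to BO_d$. Fix a nondegenerate symmetric form $\beta$ on $V=\CC^d$, where $d\geq2$, and an isotropic vector $e\neq0$. The group $O_d$ acts transitively on nonzero isotropic vectors, and the stabilizer of $e$ is $H=O_{d-2}\ltimes\CC^{d-2}$.

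\begin{lemma}[\cite{HJNY}]\label{lem:cone}
The map $\Giso_d\to BH$ that remembers the form and the unit is a homotopy equivalence. Hence $|\Giso_d|\simeq|BO_{d-2}|$.
\end{lemma}

\begin{proof}
We have $\Giso_d=[W/H]$, where $W$ is the nonempty affine scheme of commutative associative products on $V$ with unit $e$ for which $c(x,y,z)=\beta(xy,z)$ is symmetric. We show that $W$ is contractible.

Write $V=\CC e\oplus V'\oplus\CC f$, where $e,f$ is a hyperbolic pair orthogonal to $V'$. Let $g_s$ act on the three summands by $1,s,s^2$. It fixes $e$ and multiplies $\beta$ by $s^2$. So the product $g_s^{-1}(g_sx\cdot g_sy)$ lies in $W$, and it corresponds to
\[
c_s(x,y,z)=s^{-2}c(g_sx,g_sy,g_sz).
\]
Take $x,y,z$ homogeneous. If one of them is $e$, then $c_s(x,y,z)$ is determined by $\beta$. If none lies in $\CC e$, it is $c(x,y,z)$ times a positive power of $s$. Thus $c_s$ extends to $s=0$, and $c_0$ does not depend on $c$.
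\end{proof}

The next proposition rests on the observation that $\Giso_d$ and $\Gor_d$ differ, up to homotopy, only over the reduced algebra.

\begin{proposition}\label{prop:oriented}
\leavevmode
\begin{enumerate}
\item\label{it:rational} For $d\geq2$, restriction gives $H^*(\Gor_d;\QQ)\simeq H^*(\Giso_d;\QQ)\simeq H^*(BO_{d-2};\QQ)$.
\item\label{it:integral} For all $d$, the map $|\Gor_d|\to BO$ is homologically $d$-connected.
\end{enumerate}
\end{proposition}

\begin{proof}
Part~\ref{it:integral} is clear for $d=0$. It holds for $d=1$, since $\Gor_1=\Gm$ carries the form $\langle\lambda\rangle$, which has $w_1\neq0$. Let $d\geq2$.

Suppose that $A$ is a nonreduced Gorenstein algebra with $r$ local factors. Its orientations form the preimage of $(\CC^*)^r$ under the restriction $A^\vee\to\Soc(A)^\vee=\CC^r$. Since $1\notin\Soc(A)$, the hyperplane $\varphi(1)=0$ also surjects onto $\CC^r$. Hence $\Giso_d\to\Gor_d$ is a homotopy equivalence on the fibers over $A$.

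The reduced algebras form the open substack $BS_d\subset\cG_d$, and the two fibers over it are
\[
D=(\CC^*)^d\qquad\text{and}\qquad D^0=\{\lambda\in D\mid \lambda_1+\dots+\lambda_d=0\}.
\]
By Corollary~\ref{cor:excision}, with coefficients in any field $k$,
\begin{equation}\label{eq:relative}
H^*(\Gor_d,\Giso_d)=H^*_{S_d}(D,D^0).
\end{equation}
The ring $H^*(D)$ is the exterior algebra on the classes $e_1,\dots,e_d$ of the coordinates. By~\cite{OS}, or directly if $d=2$, the ring $H^*(D^0)$ is its quotient by the ideal generated by $\theta=\sum_i(-1)^ie_1\cdots\widehat{e_i}\cdots e_d$. So $H^*(D,D^0)$ has a basis $\theta,\ e_1\cdots e_d$, in degrees $d-1$ and $d$, and $S_d$ acts on both elements by the sign. For $k=\QQ$ the groups~\eqref{eq:relative} therefore vanish, which proves~\ref{it:rational}. For any $k$ they vanish in degrees less than $d-1$. In degree $d-1$ we get $k$ if the characteristic is two, and zero otherwise.

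The map $|BO_d|\to BO$ is $d$-connected, and all homology groups involved are finitely generated. By Lemma~\ref{lem:cone}, it remains to show that for every prime field $k$ the map
\[
\rho\colon H^i(BO_d,BH)\to H^i(\Gor_d,\Giso_d)
\]
is injective for $i\leq d$ and surjective for $i\leq d-1$.

If $k\neq\FF_2$, the source is the ideal generated by the Pontryagin class $p_{\lfloor d/2\rfloor}$. It starts in degree $4\lfloor d/2\rfloor>d$, and we are done.

Let $k=\FF_2$. The source is the ideal $(w_{d-1},w_d)$. In degrees at most $d$ it has the basis $w_{d-1}$, $w_1w_{d-1}$, $w_d$. It suffices to check that these classes remain independent on $[D/S_d]$; surjectivity in degree $d-1$ then follows by dimension. On $D$ the total Stiefel--Whitney class is $\prod_i(1+e_i)$, so $w_{d-1}$ and $w_d$ are nonzero. Next, the locus $\lambda_1=\lambda_2=1$ is fixed by a transposition, which gives a map $BS_2\times(\CC^*)^{d-2}\to[D/S_d]$. There the total class is $(1+a)\prod_{i\geq3}(1+e_i)$, where $a$ generates $H^1(BS_2)$. So $w_d$ restricts to zero, while $w_1w_{d-1}$ restricts to $a^2e_3\cdots e_d\neq0$. This proves independence.
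\end{proof}

Adding a fixed oriented point gives maps $\Gor_{d-1}\to\Gor_d$, which commute up to homotopy with the maps to $BO$. We obtain the following.

\begin{corollary}\label{cor:orientedStability}
We have $H_i(\Gor_d,\Gor_{d-1};\ZZ)=0$ for $i<d$.\qed
\end{corollary}

\section{Forgetting the orientation}\label{sec:forgetting}

The orientations of a \emph{connected} scheme form a single circle, up to homotopy. In this section we reduce the general case to this one.

By a \emph{graded monoid} we mean an $E_\infty$-space $R=\coprod_{d\geq0}R_d$ over $\NN$ with $R_0$ contractible. Graded monoids are closed under colimits of $E_\infty$-spaces. Finite coproducts are given by products of spaces, and sifted colimits are computed on the underlying spaces~\cite[\S3.2.3, \S3.2.4]{HA}. Disjoint union of schemes makes $|\Gor|$ and $|\cG(X)|$ into graded monoids.

\subsection{Indecomposables}
For $d\geq1$ let $K_d$ be the category of finite sets $I$ with positive integer weights $(d_i)_{i\in I}$ of sum $d$. Its morphisms are the surjections for which the weight of an element is the sum of the weights of its preimages. A graded monoid $R$ gives a functor $I\mapsto\prod_iR_{d_i}$ on $K_d$, whose value at the terminal object is $R_d$. We put
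\[
L_d(R)=\colim_{I\in K_d,\ |I|\geq2}\ \prod_{i\in I}R_{d_i},\qquad Q_d(R)=\operatorname{cofiber}\big(L_d(R)_+\to (R_d)_+\big).
\]

\begin{lemma}\label{lem:indecomposables}
\leavevmode
\begin{enumerate}
\item\label{it:detect} A map of graded monoids that induces homology isomorphisms on all $Q_d$ is a homology isomorphism.
\item\label{it:colimits} The functor $Q_d$ from graded monoids to pointed spaces preserves colimits.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $L_d(R)$ is built from the $R_e$ with $e<d$ by products and colimits. So~\ref{it:detect} follows by induction on $d$ and the five lemma. The same description shows that $Q_d$ preserves sifted colimits. It remains to treat finite coproducts, and the empty one is clear.

Let $R$ be free on a space $V=\coprod_{d\geq1}V_d$. A point of $R_d$ is a finite set $J$ with labels in $V$. Over this point, the homotopy fiber of $\prod_{i\in I}R_{d_i}\to R_d$ is the set of morphisms $J\to I$ in $K_d$. Hence the homotopy fiber of $L_d(R)\to R_d$ is the nerve of the poset of partitions of $J$ into at least two parts. This poset is empty if $|J|=1$. Otherwise it has a finest element and is contractible. Therefore $Q_d(R)=(V_d)_+$, and $Q_d$ preserves coproducts of free objects. Every graded monoid is a geometric realization of free ones, so $Q_d$ preserves all finite coproducts.
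\end{proof}

Let $\cM$ be $\Gor$ or $\cG(X)$. The disjoint union maps $\prod_i\cM_{d_i}\to\cM_d$ are affine and \'etale, because they parameterize systems of orthogonal idempotents. In particular, the schemes with at least $r$ points form an open substack $\cM_d^{\geq r}$.

\begin{lemma}\label{lem:latching}
The map $L_d(|\cM|)\to|\cM_d|$ identifies $L_d(|\cM|)$ with $|\cM_d^{\geq2}|$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:fiber} over $\cM_d^{\geq2}$. The fiber of $\prod_i\cM_{d_i}$ over $Z$ is the set of decompositions $Z=\coprod_iZ_i$ with $\deg Z_i=d_i$. The colimit of these sets is the nerve of the poset of partitions of the support of $Z$ into at least two parts, which is contractible.
\end{proof}

\subsection{The quotient by the circle}
The group $\Gm$ acts on $\Gor$ by rescaling orientations, and this action commutes with disjoint unions. Consider the morphism
\[
X\times\Gor\to\cG(X)
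\]
that sends $(x,Z,\varphi)$ to $Z$ with the constant map to $x$. It is $\Gm$-invariant and commutes with disjoint unions in the second variable. These structures are expressed by finite products, so they pass to homotopy types. We obtain a diagram of graded monoids indexed by the space
\[
B=|X|\times BT,
\]
with value $|\Gor|$ at each point, together with a map from its colimit to $|\cG(X)|$. For $X$ a point the next statement is Theorem~\ref{thm:introColimit}.

\begin{theorem}\label{thm:colimit}
The map of graded monoids $\gamma\colon\colim_B|\Gor|\to|\cG(X)|$ induces homotopy equivalences on all $Q_d$. It is an isomorphism on integral homology.
\end{theorem}

\begin{proof}
Let $d\geq1$ and put $\cY'=X\times[\Gor_d/\Gm]$, $\cY=\cG_d(X)$ and $\cU=\cG_d^{\geq2}$. The stack $[\Gor_d/\Gm]$ is open in a projective bundle over $\cG_d$, so $\cY'$ is a smooth $\cG_d$-scheme. By Lemmas~\ref{lem:indecomposables}\ref{it:colimits} and~\ref{lem:latching}, the map $Q_d(\gamma)$ is the map of cofibers
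\[
|\cY'|/|\cY'_\cU|\to|\cY|/|\cY_\cU| .
\]
A point outside $\cU$ is a local algebra $(A,\mathfrak m)$. Over it, the fiber of $\cY'$ is isomorphic to $X\times A^*/\CC^*=X\times(1+\mathfrak m)$, and the fiber of $\cY$ is $\Hom(\Spec A,X)$. Both project to $X$ by homotopy equivalences, compatibly with the map between them. By Corollary~\ref{cor:excision}, the map $Q_d(\gamma)$ is an equivalence. We conclude by Lemma~\ref{lem:indecomposables}\ref{it:detect}.
\end{proof}

\section{The Gorenstein locus for large $d$}\label{sec:stable}

We first show that the stability in Corollary~\ref{cor:orientedStability} survives the colimit over $B$. We then compute this colimit after group completion.

\subsection{Stability}
We use chain complexes of abelian groups $M=\bigoplus_{d\geq0}M_d$ with an additional grading. We say that $M$ has \emph{offset $c$} if $H_i(M_d)=0$ whenever $d\geq1$ and $i<d+c$. An \emph{algebra} will mean a graded $E_\infty$-algebra $C$ with $C_0=\ZZ$; it has a natural augmentation $C\to\ZZ$. For $t\in H_0(C_1)$ and a $C$-module $M$, we write $M/t$ for the cone of multiplication by $t$.

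Taking chains is a colimit-preserving functor from graded monoids to algebras. If $C$ is the algebra of chains on $R$ and $t$ is the class of a point, then $(C/t)_d$ computes $H_*(R_d,R_{d-1})$.

\begin{lemma}\label{lem:offset}
Let $C\to E$ be a map of algebras, let $t\in H_0(C_1)$ and put $S=\ZZ\otimes_CE$.
\begin{enumerate}
\item\label{it:down} If $E=\ZZ[t]$ and $C/t$ has offset $0$, then $S$ has offset $1$.
\item\label{it:up} If $S$ has offset $1$ and $E/t$ has offset $0$, then $C/t$ has offset $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the cone of $C\to E$. Put $N^{1}=N$, and let $N^{e+1}$ be the cone of the multiplication map $C\otimes N^e_e\to N^e$. By induction, $N^e$ is concentrated in gradings at least $e$, and $N^e_e\simeq(\ZZ\otimes_CN)_e\simeq S_e$. It follows that $(N/t)_d$ has a finite filtration with subquotients
\[
(C/t)_{d-e}\otimes S_e,\qquad e=1,\dots,d,
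\]
the last of which is the quotient $S_d$.

In case~\ref{it:down} we have $(N/t)_d=(C/t)_d[1]$ for $d\geq1$, which has no homology below degree $d+1$. By induction on $d$ the same holds for the subquotients with $e<d$, and hence for $S_d$.

In case~\ref{it:up}, induction on $d$ shows that no subquotient has homology below degree $d+1$. So $(C/t)_d$, which is the fiber of $(E/t)_d\to(N/t)_d$, has no homology below degree $d$.
\end{proof}

\begin{theorem}\label{thm:stability}
For the maps given by adding a fixed reduced point, we have $H_i(\cG_d(X),\cG_{d-1}(X);\ZZ)=0$ for $i<d$.
\end{theorem}

\begin{proof}
Let $C$ be the algebra of chains on $|\Gor|$. The degree map $|\Gor|\to\NN$ is $T$-invariant and gives $C\to\ZZ[t]$. By Corollary~\ref{cor:orientedStability} and Lemma~\ref{lem:offset}\ref{it:down}, the algebra $S=\ZZ\otimes_C\ZZ[t]$ has offset $1$.

Let $C'$, $E'$ and $S'$ be the colimits over $B$, in algebras, of $C$, $\ZZ[t]$ and $S$. Pushouts commute with colimits, so $S'=\ZZ\otimes_{C'}E'$. Algebras of offset $1$ are closed under tensor products and sifted colimits, hence under all colimits. Thus $S'$ has offset $1$.

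The graded monoid $\colim_B\NN$ is the union of the symmetric products $\Sym^dB$. Indeed, this holds when $B$ is a set, and both sides commute with geometric realization of simplicial sets. For a connected complex $B$ we have $H_i(\Sym^dB,\Sym^{d-1}B;\ZZ)=0$ for $i<d$, by~\cite[\S22]{Steenrod}. So $E'/t$ has offset $0$.

By Lemma~\ref{lem:offset}\ref{it:up}, the complex $C'/t$ has offset $0$. By Theorem~\ref{thm:colimit}, the algebra $C'$ is the algebra of chains on $|\cG(X)|$.
\end{proof}

\begin{remark}
The range cannot be extended to $i\leq d$. The stack $\cG_3$ is the quotient of the space of nonzero binary cubics by $GL_2$, so $b_4(\cG_3)=2$, whereas $b_4(\cG_4)\geq3$ by Example~\ref{ex:degreeFour}. We do not know the optimal range for large $d$.
\end{remark}

\subsection{The limit}\label{sec:proofMain}
An $E_\infty$-space $R$ has a group completion $R^\gp$, which is a connective spectrum, and the functor $R\mapsto R^\gp$ preserves colimits. Suppose that $R$ is a graded monoid with all $R_d$ connected. By the group completion theorem~\cite{MS}, the natural map
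\begin{equation}\label{eq:telescope}
R_\infty=\colim(R_0\to R_1\to\cdots)\to\Omega^\infty_0R^\gp
\end{equation}
is a homology isomorphism. A homology isomorphism of connected infinite loop spaces is an equivalence. So a map of such monoids that induces a homology isomorphism on $R_\infty$ induces an equivalence on $R^\gp$.

The group completion of $\coprod_d|BO_d|$ is the ring spectrum $\ko$, with multiplication induced by the tensor product of forms~\cite{GGN}. Rescaling a form by $\lambda$ is the same as tensoring with $\langle\lambda\rangle$. Hence $T$ acts on $\ko$ by $\ko$-module automorphisms.

\begin{proposition}\label{prop:splitting}
The spectrum of homotopy orbits $\ko_{hT}$ is equivalent to $\bigoplus_{j\geq0}\Sigma^{4j}\ku$.
\end{proposition}

\begin{proof}
The action is a local system $\mathcal L$ of $\ko$-modules on $\CC\PP^\infty$ with fiber $\ko$. Let $M_k$ be its colimit over $\CC\PP^k$, so that $\ko_{hT}=\colim_kM_k$.

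The module $M_1$ is the cofiber of the map $\Sigma\ko\to\ko$ given by the clutching function of $\mathcal L$ on the sphere $\CC\PP^1$. This function is the loop $\lambda\mapsto\langle\lambda\rangle$. It has $w_1\neq0$, so it represents the generator $\eta$ of $\pi_1\ko=\ZZ/2$. Thus $M_1=\ko\wedge C\eta$, where $C\eta=S^0\cup_\eta e^2$. By Wood's theorem $\ko\wedge C\eta\simeq\ku$, see~\cite[\S3]{Mathew}.

Let $j\geq1$ and choose a line in $\CC\PP^{2j+1}$ disjoint from $\CC\PP^{2j-1}$. Its complement deformation retracts onto $\CC\PP^{2j-1}$. Its normal bundle $\mathcal O(1)^{\oplus2j}$ is trivial as a real bundle, since it has rank at least four and $w_2=0$. By excision,
\[
M_{2j+1}/M_{2j-1}\simeq\Sigma^{4j}M_1 .
\]
So $M_{2j+1}$ is the cofiber of a $\ko$-linear map $\Sigma^{4j-1}\ko\wedge C\eta\to M_{2j-1}$, which corresponds to a map of spectra $\Sigma^{4j-1}C\eta\to M_{2j-1}$. The source of the latter has only odd cells. By induction the target has only even homotopy groups, so the map is null. Hence $M_{2j+1}\simeq M_{2j-1}\oplus\Sigma^{4j}\ku$, compatibly with the inclusion of $M_{2j-1}$.
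\end{proof}

\begin{lemma}\label{lem:simplyConnected}
If $X$ is simply connected, then so is $\cG_d(X)$.
\end{lemma}

\begin{proof}
The fibers of $\cG_d(X)\to\cG_d$ are simply connected, so by Lemma~\ref{lem:fiber} it suffices to treat $\cG_d$. We may assume $d\geq2$. The fibers of $\Giso_d\to\cG_d$ were described in the proof of Proposition~\ref{prop:oriented}; they are nonempty and connected. By Lemmas~\ref{lem:fiber} and~\ref{lem:cone}, the stack $\cG_d$ is connected and $\pi_1(\Giso_d)=\pi_0(O_{d-2})$ surjects onto $\pi_1(\cG_d)$.

For $d=2$ this group is trivial. For $d\geq3$ it has order two and is detected by $w_1$. Its generator is then represented by a small loop in $D^0$ around the hyperplane $\lambda_1=0$. This loop lies in a fiber over $\cG_d$, so its image is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:oriented}\ref{it:integral}, the $T$-equivariant map $|\Gor|\to\coprod_d|BO_d|$ induces an equivalence $|\Gor|^\gp\simeq\ko$. The stacks $\cG_d(X)$ are connected by Theorem~\ref{thm:stability}. Theorem~\ref{thm:colimit} and Proposition~\ref{prop:splitting} now give
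\[
|\cG(X)|^\gp\simeq\colim_B\ko\simeq\ko_{hT}\wedge X_+\simeq\bigoplus_{j\geq0}\Sigma^{4j}\ku\wedge X_+ .
\]
Consider the maps
\[
|\HGor_d(X)|\to|\cG_d(X)|\to\Omega^\infty_0|\cG(X)|^\gp .
\]
The first is $(2n-2d+3)$-connected by Lemma~\ref{lem:hilb}. The second is homologically $d$-connected by Theorem~\ref{thm:stability} and~\eqref{eq:telescope}. This proves the statement on homology.

Let $X$ be simply connected. The middle space is simply connected by Lemma~\ref{lem:simplyConnected}, and the last one has fundamental group $\ku_1(X)=H_1(X;\ZZ)=0$. By the relative Hurewicz theorem, the second map is $d$-connected.
\end{proof}

\subsection{Characteristic classes}\label{sec:classes}

\begin{proof}[Proof of Corollary~\ref{cor:affine}]
Part~\ref{it:homotopy} follows from $\pi_*\ku=\ZZ[b]$ with $b$ of degree two.

For~\ref{it:ring}, let $Y=\Omega_0^\infty|\cG|^\gp$. Its rational cohomology is the polynomial ring on its primitive classes. In degree $2k$ these form a space dual to $\pi_{2k}(Y)\otimes\QQ$, so of dimension $\lfloor k/2\rfloor+1$. The bundles $\cE_j$ are additive under disjoint union. They therefore define maps of spectra $|\cG|^\gp\to\ku$, and the classes $\ch_k(\cE_j)$ are restrictions of primitive classes on $Y$. It suffices to show that, for fixed $k$, those with $1\leq j\leq\lfloor k/2\rfloor+1$ are linearly independent.

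We evaluate them on the algebras $\CC[x]/(x^e)$, for all $e\geq1$, with $\Gm$ acting on $x$ with weight $u$. The generator of $\omega$ has weight $-(e-1)u$. With $s_j=\frac12-j$ we get
\[
\ch(\cE_j)=\exp\big(s_j(e-1)u\big)\cdot\frac{\sinh(eu/2)}{\sinh(u/2)} .
\]
Write the last factor as $\sum_{a\geq0}f_a(e)u^{2a}$, where the $f_a$ are polynomials. Then
\[
\ch_k(\cE_j)=u^k\sum_{a=0}^{\lfloor k/2\rfloor}\frac{s_j^{k-2a}}{(k-2a)!}\,(e-1)^{k-2a}f_a(e).
\]
We have $f_0(e)=e$. For $a\geq1$ we have $f_a(1)=0$, and $f_a'(1)$ is the coefficient of $u^{2a}$ in $\frac u2\coth\frac u2$. This is the Bernoulli number $B_{2a}$ divided by $(2a)!$, so it is nonzero. Hence the polynomials $(e-1)^{k-2a}f_a(e)$ vanish at $e=1$ to the distinct orders $k,k-1,k-3,\ldots$, and they are linearly independent.

A relation $\sum_j\alpha_j\ch_k(\cE_j)=0$ thus forces $\sum_j\alpha_js_j^{k-2a}=0$ for $0\leq a\leq\lfloor k/2\rfloor$. The numbers $s_j^2$ are distinct and nonzero, so all $\alpha_j$ vanish by Vandermonde's determinant.

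For~\ref{it:torsion}, recall that $H^*(\ku;\FF_p)$ contains as a summand the quotient of the Steenrod algebra by the left ideal generated by the first two Milnor primitives~\cite[Part~III, \S16]{Adams}. In particular it is nonzero in the odd degree $2p^2-1$. Choose $j$ with $4j>2p^2$. The space $\Omega^\infty\Sigma^{4j}\ku$ is a factor of $Y$, and below degree $8j-1$ its reduced cohomology is that of $\Sigma^{4j}\ku$. So $Y$ has mod $p$ cohomology in an odd degree. Its rational cohomology is even, hence its integral homology has $p$-torsion. By Theorem~\ref{thm:main} this torsion appears in $\HGor_d(\Aff^n)$ for large $m$.
\end{proof}

\section{The Gorenstein locus for arbitrary $d$}\label{sec:weights}

In this section cohomology has rational coefficients. For stacks and pairs of stacks it carries a mixed Hodge structure, obtained by applying~\cite{Deligne} to the nerve of an atlas. By Lemma~\ref{lem:hilb} we may replace $\HGor_d(\Aff^\infty)$ by $\cG_d$.

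Call a graded mixed Hodge structure $V=\bigoplus_{i\geq0}V^i$ \emph{tame} if it has only types $(k,k)$ with $k\geq0$, and if $\bigoplus_i\gr^W_{2k}V^i$ is finite dimensional for each $k$. In this case we put
\[
\chi(V)=\sum_{i,k}(-1)^i\dim\big(\gr^W_{2k}V^i\big)\,q^k\in\ZZ[[q]].
\]
If two of the three terms of a long exact sequence are tame, then so is the third, and $\chi$ is additive. Tensor products and graded symmetric powers of tame structures are tame.

Let $\cM$ be $\cG$ or $\Gor$. For $d\geq1$ let $\Lambda_d(\cM)=H^*(\cM_d,\cM_d^{\geq2})$ be the cohomology with support in the locus of local algebras.

\begin{lemma}\label{lem:plethystic}
The structures $H^*(\cM_d)$ are tame for all $d$ if and only if the $\Lambda_d(\cM)$ are tame for all $d$. In this case
\[
\sum_{d\geq0}\chi\big(H^*(\cM_d)\big)z^d=\Exp\Big(\sum_{d\geq1}\chi\big(\Lambda_d(\cM)\big)z^d\Big).
\]
\end{lemma}

\begin{proof}
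Consider the \'etale map
\[
\Big[\coprod_{d_1+\dots+d_r=d,\ d_i\geq1}\cM_{d_1}\times\dots\times\cM_{d_r}\Big/S_r\Big]\to\cM_d^{\geq r}.
\]
Its fiber over $Z$ is the set of partitions of the support into $r$ parts, which is a single point if $Z\notin\cM_d^{\geq r+1}$. The preimage of $\cM_d^{\geq r+1}$ is the locus where some factor is disconnected. Corollary~\ref{cor:excision} and the K\"unneth formula give an isomorphism of mixed Hodge structures
\[
\bigoplus_dH^*(\cM_d^{\geq r},\cM_d^{\geq r+1})\simeq\Sym^r\Big(\bigoplus_{e\geq1}\Lambda_e(\cM)\Big),
\]
which respects the grading by $d$. For $r\geq2$ the part of grading $d$ involves only the $\Lambda_e(\cM)$ with $e<d$. Now use the long exact sequences of the filtration $\cM_d=\cM_d^{\geq1}\supset\dots\supset\cM_d^{\geq d+1}=\emptyset$. The first claim follows by induction on $d$. The second follows by summing over $r$, since $\chi$ takes the graded symmetric algebra to $\Exp$.
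\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
The stack $\Gor_0$ is a point and $\Gor_1=\Gm$. For $d\geq2$, Proposition~\ref{prop:oriented}\ref{it:rational} shows that $H^*(\Gor_d)$ is a polynomial ring on classes of degree $4i$ and type $(2i,2i)$, where $1\leq i\leq\lfloor d/2\rfloor-1$. So all $H^*(\Gor_d)$ are tame, and their generating series is $F$. By Lemma~\ref{lem:plethystic}, the $\Lambda_d(\Gor)$ are tame, with generating series $\Log F$.

By the proof of Theorem~\ref{thm:colimit} with $X$ a point, pullback identifies $\Lambda_d(\cG)$ with the cohomology of $[\Gor_d/\Gm]$ supported over the local algebras. The Gysin sequence of the $\Gm$-torsor $\Gor_d\to[\Gor_d/\Gm]$ therefore reads
\[
\cdots\to\Lambda_d^{i-2}(\cG)(-1)\to\Lambda_d^i(\cG)\to\Lambda_d^i(\Gor)\to\Lambda_d^{i-1}(\cG)(-1)\to\cdots .
\]
By induction on $i$, the structure $\Lambda^i_d(\cG)$ has only types $(k,k)$ with $k\geq0$. By induction on $k$, the space $\bigoplus_i\gr^W_{2k}\Lambda^i_d(\cG)$ is finite dimensional. So $\Lambda_d(\cG)$ is tame, and
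\[
(1-q)\,\chi\big(\Lambda_d(\cG)\big)=\chi\big(\Lambda_d(\Gor)\big).
\]
The theorem follows from Lemma~\ref{lem:plethystic} applied to $\cG$.
\end{proof}

\begin{example}
We have
\[
\Log F=(1-q)z+qz^2+q^2z^3+\Big(q^3+\frac{q^4}{1-q^2}\Big)z^4+\Big(q^4+\frac{q^5}{1-q^2}\Big)z^5+\cdots .
\]
This gives $P_1=1$, $P_2=1/(1-q)$ and, with $\Delta=(1-q)(1-q^2)$,
\[
P_3=\frac{1-q^4}{\Delta},\qquad P_4=\frac{1+q^2+q^3-q^5}{\Delta},\qquad P_5=\frac{1+q^2+2q^3+2q^4-q^6}{\Delta}.
\]
The value of $P_3$ agrees with the description of $\cG_3$ by nonzero binary cubics. In $P_4=1+q+3q^2+\cdots$ the coefficient of $q^2$ matches the three classes $c_1(\cE_0)^2$, $c_2(\cE_0)$ and $\kappa$ of Example~\ref{ex:degreeFour}.
\end{example}

\end{document}
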